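\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tf}{\textsc{f}}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cF}{\mathcal F}
\newcommand{\ind}{\mathbf 1}
\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\ts}{\theta_\star}

\title[Exact criterion and infinite order transition for pinning]{Disorder relevance for the pinning model: exact criterion, sharp $\gamma$-stable critical point shift and infinite order transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pinning of a renewal with tail exponent $\ga>0$ by an IID environment with finite mean. For $\ga<1$, we show that the quenched and annealed critical points coincide if and only if the moments of order $1/(1-\ga)$ of the partition function at the annealed critical point are at most one. If they coincide, the two free energies are asymptotically equivalent, except possibly at the $L^2$ threshold. Whenever they differ, the transition is of infinite order. For environments with tail exponent $\gamma\in(1,2)$, we find an asymptotic equivalent of the critical point shift for every $\ga>1-\gamma^{-1}$, and we show that its logarithm is of order $-\gb^{-\gamma/2}$ when $\ga=1-\gamma^{-1}$. This sharpens both main theorems of Lacoin and Sohier, proves their smoothing conjecture and disproves their conjectured marginal criterion.
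\end{abstract}
\maketitle

\section{Introduction}

A basic question on disordered systems is whether a phase transition keeps its features when impurities are added. Harris \cite{Ha} proposed to read the answer from a critical exponent of the pure system. The pinning of a renewal process is a natural test, since this exponent can be tuned through the tail exponent $\ga$ of the renewal. When the random weights have finite variance, weak disorder is irrelevant for $\ga<1/2$ \cite{Al,GT2} and relevant for $\ga>1/2$ \cite{GT1,DGLT,AZ}. The marginal case was settled in \cite{GLT,BL}.

\medskip

Lacoin and Sohier \cite{LS} discovered that the threshold moves to $1-\gamma^{-1}$ when the weights have tail exponent $\gamma\in(1,2)$. They identified exponents on both sides of this threshold. They left as conjectures the sharp asymptotics, the criterion at the threshold and the regularity of the transition.

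\medskip

The last question is a long-standing one even for Gaussian disorder. The free energy is known to vanish at least quadratically \cite{GT1,CdH}, while an essential singularity is predicted \cite{TC,DR}. The prediction has been confirmed for a recursive toy model \cite{CDD} but, to our knowledge, not for the pinning model.

\medskip

In this paper we address these questions through one quantity, the largest order for which the moments of the partition function stay bounded. The criterion and the results on the order of the transition hold for general IID environments.

\section{Model and results}

\subsection{Setup}

Let $\tau=(\tau_k)_{k\ge0}$, with law $\bP$ and $\tau_0=0$, be a recurrent renewal process on the integers. We always assume that $K(n):=\bP[\tau_1=n]$ is regularly varying with index $-(1+\ga)$, where $\ga>0$. Some statements use the assumption of \cite{LS},
\begin{equation}\label{K}
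K(n)\sim C_Kn^{-(1+\ga)}.
\end{equation}
We set $u(n):=\bP[n\in\tau]$ and $\bar K(n):=\bP[\tau_1>n]$.

Let $(\go_n)_{n\in\mathbb Z}$, with law $\bbP$, be IID and non-constant, with $\go_1\ge-1$ and $\bbE[\go_1]=0$. The $\gamma$-stable case is the one where
\begin{equation}\label{G}
\bbP[\go_1\ge x]\sim C_\bbP x^{-\gamma},\qquad\gamma\in(1,2).
\end{equation}
For $\gb\in(0,1)$ and $h\in\mathbb R$, put $\xi_n:=1+\gb\go_n$ and $\zeta_n:=e^h\xi_n$. We also allow $\gb=1$ when $\log(1+\go_1)$ is integrable. This covers the usual exponential weights, and in particular Gaussian disorder. The pinned and free partition functions are
\[
Z_n=Z_n(h):=\bE\Big[\ind_{\{n\in\tau\}}\prod_{i\in\tau\cap[1,n]}\zeta_i\Big],\qquad W_n:=\bE\Big[\prod_{i\in\tau\cap[1,n]}\zeta_i\Big].
\]

\subsection{Free energy and earlier results}

The free energy $\tf(\gb,h):=\lim n^{-1}\log Z_n$ exists almost surely and in $L^1$ \cite[Theorem 4.1]{Gi}. It is deterministic, non-negative, convex and non-decreasing in $h$. We set $h_c=h_c(\gb):=\inf\{h:\tf(\gb,h)>0\}$. Jensen's inequality gives $\tf(\gb,h)\le\tf(0,h)$, and so $h_c\ge0$. For $h>0$, the pure free energy solves $\sum_ne^{h-n\tf(0,h)}K(n)=1$.

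Under \eqref{K} and \eqref{G}, Theorems 2.3 and 2.4 of \cite{LS} give the following.
\begin{itemize}
\item If $\ga<1-\gamma^{-1}$ and $\gb$ is small, then $h_c=0$ and $\tf(\gb,h)=h^{1/\ga+o(1)}$.
\item If $\ga>1-\gamma^{-1}$, then $h_c(\gb)=\gb^{\nu+o(1)}$, where
\[
\nu:=\frac{\ga\gamma}{1-\gamma(1-\ga)}\ \text{ if }\ga<1,\qquad\nu:=\gamma\ \text{ if }\ga\ge1.
\]
\end{itemize}
For $\ga=1-\gamma^{-1}$, Lacoin \cite{La1} proved $h_c(\gb)\ge\exp(-C\gb^{-2\gamma})$, and suggested that the optimal power could be $\gb^{-\gamma}$. The intermediate disorder limit for $\ga\in(1-\gamma^{-1},1)$ was obtained by Gomez \cite{Go}.

\subsection{Results}

We begin with a criterion which is valid at every temperature.

\begin{theorem}\label{T1}
If $\ga\ge1$, then $h_c(\gb)>0$. If $\ga<1$, then
\[
h_c(\gb)=0\quad\Longleftrightarrow\quad\bbE\big[Z_n(0)^{1/(1-\ga)}\big]\le1\ \text{ for all }n.
\]
\end{theorem}

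\begin{corollary}\label{C1}
Assume \eqref{G}. Then $h_c(\gb)>0$ for all $\gb\in(0,1)$ if and only if $\ga\ge1-\gamma^{-1}$, whatever the slowly varying factor in $K$.
\end{corollary}

Conjecture 2.6 of \cite{LS} proposes instead the divergence of $\sum u(n)^\gamma$ as the criterion. It is therefore false: if $\ga=1-\gamma^{-1}$ and $K(n)\sim Cn^{-(1+\ga)}\log n$, the series converges by \eqref{ren} below.

The next two theorems describe the transition on each side of the criterion.

\begin{theorem}\label{T2}
Suppose that $h_c(\gb)=0$ and that $\mathrm{Var}(\xi_1)\sum_{n\ge1}u(n)^2\ne1$. (The second condition always holds under \eqref{G}.) Then
\[
\tf(\gb,h)\sim\tf(0,h)\qquad\text{as }h\to0+.
\]
\end{theorem}

\begin{theorem}\label{T3}
Suppose that $h_c(\gb)>0$. Then $\tf(\gb,h_c+v)=O(v^k)$ as $v\to0+$, for every $k$. If \eqref{K} holds, there is $c>0$ such that for all small $v>0$,
\begin{equation}\label{ess}
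\tf(\gb,h_c+v)\le\exp\big(-c\,(v|\log v|)^{-1/3}\big).
\end{equation}
\end{theorem}

This proves Conjecture 2.7 of \cite{LS}, namely that $\tf(\gb,h_c+v)\le C_\gb v^{\gamma/(\gamma-1)}$ for $v\in[0,1]$ under \eqref{K} and \eqref{G}. Indeed, in the remaining case $h_c=0$, Corollary \ref{C1} gives $1/\ga>\gamma/(\gamma-1)$, and the annealed bound $\tf(0,v)\le Cv^{1/\ga}$ suffices.

Our last result concerns the size of the shift.

\begin{theorem}\label{T4}
Assume \eqref{K} and \eqref{G}. The following holds as $\gb\to0+$.
\begin{itemize}
\item[(i)] If $\ga=1-\gamma^{-1}$, there are $c,C\in(0,\infty)$ such that
\[
\exp(-C\gb^{-\gamma/2})\le h_c(\gb)\le\exp(-c\gb^{-\gamma/2}).
\]
\item[(ii)] If $1-\gamma^{-1}<\ga<1$, then $\gb^{-\nu}h_c(\gb)$ has a limit in $(0,\infty)$.
\item[(iii)] If $\ga\ge1$, let $\mu_\gb:=\bE[\tau_1]$ for $\ga>1$ and $\mu_\gb:=\gamma C_K|\log\gb|$ for $\ga=1$. Then
\[
h_c(\gb)\sim C_\bbP\,\frac{\Gamma(2-\gamma)\,\Gamma\big(\gamma-\frac1{1+\ga}\big)}{(\gamma-1)\,\Gamma\big(\frac\ga{1+\ga}\big)}\;\mu_\gb^{1-\gamma}\gb^\gamma.
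\]
\end{itemize}
\end{theorem}

Theorems \ref{T2} and \ref{T4}(ii) establish the asymptotics predicted in \cite[Remark 2.5]{LS}. For light-tailed disorder, counterparts of Theorems \ref{T2}, \ref{T4}(ii) and \ref{T4}(iii) are found in \cite{GT2}, \cite{CTT} and \cite{BCPSZ} respectively.

\subsection{Open questions}

The prediction of \cite{DR} is $\tf(\gb,h_c+v)=\exp(-v^{-1/2+o(1)})$. The bound \eqref{ess} falls short of it, and we prove no lower bound. We do not show that $\gb^{\gamma/2}\log h_c(\gb)$ converges in case (i). We also do not know whether Theorem \ref{T2} holds at the $L^2$ threshold.

\subsection{About the proofs}

Let $\kappa$ be the largest order for which the moments of $Z_n$ stay bounded. Then $\sup_nZ_n$ exceeds $x$ with probability at most $x^{-\kappa}$. On the other hand, a stretch of length $O(\log x)$ produces a gain $x$ with nearly that probability. Since such a stretch can start anywhere, $\sum_nZ_n^s$ must converge for every $s>\kappa$. Theorems \ref{T1}--\ref{T3} all rest on this fact.

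The use of a critical moment exponent, and of supermultiplicativity to control tails, comes from the work of Junk and Lacoin on directed polymers \cite{JL1,JL2}. For that model in dimension $d\ge3$, Lacoin \cite{La2} proved that the transition is of infinite order, and Junk and Lacoin \cite{JL3} obtained a bound of the same form as \eqref{ess}. These are the closest precedents for Theorems \ref{T1} and \ref{T3}, although we use none of their results. We also use the rare stretch strategy \cite{BG}, fractional moments with coarse graining and change of measure \cite{DGLT,To}, and a differential inequality in the spirit of \cite{AN}. In the marginal case, we replace the pairs of peaks of \cite{La1} by binary trees of peaks, with a merging rule modelled on \cite{DR}.

\subsection{Organization of the paper}

Section \ref{S3} collects the tools. In Section \ref{S4} we study $\kappa$ and prove Theorem \ref{T1} and its corollary. Theorems \ref{T2}, \ref{T3} and \ref{T4} are proved in Sections \ref{S5}, \ref{S6} and \ref{S7}, which are independent of one another.

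\section{Some technical tools}\label{S3}

\subsection{Notation and renewal estimates}

Throughout, $\ts:=1/(1+\ga)$, $\cF_n:=\sigma(\xi_i,i\le n)$, and $n_\star\ge1$ is such that $K(n)>0$ for all $n\ge n_\star$. Constants $c,C$ may change from line to line. We use Potter's bounds and Karamata's theorems \cite{BGT} freely. By \cite{Do,Er} and the renewal theorem,
\begin{equation}\label{ren}
u(n)\sim\frac{\ga\sin(\pi\ga)}{\pi n^2K(n)}\quad(\ga<1),\qquad u(n)\sim\frac1{\bE[\tau_1\wedge n]}\quad(\ga\ge1).
\end{equation}

Let $Z_{a,b}$ be $Z_{b-a}$ computed in the environment shifted by $a$. It depends only on $(\xi_i)_{a<i\le b}$, and $Z_{a,a}=1$. For $a\le b\le b'$,
\begin{equation}\label{super}
Z_{a,b'}\ge Z_{a,b}Z_{b,b'}.
\end{equation}
We set $Z_{[a,b]}:=\zeta_aZ_{a,b}$ and $M_a:=\sup_{b\ge a}Z_{a,b}$. For $L\ge n_\star$, we define
\[
Y_L^{(s)}:=K(L)\Big(\sum_{1\le d\le f\le L}Z_{[d,f]}^s\Big)^{1/s},\qquad Y_L:=Y_L^{(1)}.
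\]
Thus $Y_L$ is a sum over the non-empty subsets of $\{1,\dots,L\}$, which we call trajectories. Those with $k+1$ points contribute to $\bbE[Y_L]$ the amount
\begin{equation}\label{mean}
K(L)e^{h(k+1)}\bE[(L-\tau_k)_+]\le LK(L)e^{h(k+1)}(1-\bar K(L))^k.
\end{equation}

\subsection{Finite volume criteria}

\begin{lemma}\label{rare}
For $b>1+\ga$ there is $C=C(K,b)$ such that, if $x>0$ and $q:=\bbP[Y_L\ge x]>0$,
\[
\tf(\gb,h)\ge\frac q{L+n_\star}(\log x+b\log q-C).
\]
Consequently, if $h\le h_c$ and $\theta\in(0,\ts)$, then $\sup_L\bbE[Y_L^\theta]\le C(K,\theta)$.
\end{lemma}

\begin{proof}
Consider the blocks $i(L+n_\star)+[1,L]$, $i\ge1$. Let $i_1<i_2<\cdots$ index those whose copy of $Y_L$ is at least $x$, and let $i_0=0$. The increments are IID with mean $1/q$. A jump between blocks whose indices differ by $j$ has length in $[n_\star,4jL]$, hence weight at least $cK(L)j^{-b}$. If $n$ is the first site of block $i_k+1$, then
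\[
Z_n\ge cK(L)\zeta_n\prod_{r=1}^kcx(i_r-i_{r-1})^{-b}.
\]
The law of large numbers and Jensen's inequality give the first claim. When $\tf=0$ it reads $q\le Cx^{-1/b}$, which gives the second.
\end{proof}

The next criterion is \cite[Proposition 2.5]{DGLT}. For $\theta\in(0,1)$ and $k\ge1$,
\begin{equation}\label{dglt}
\rho_k:=\bbE[\zeta_1^\theta]\sum_{j=0}^{k-1}\bbE[Z_j^\theta]\sum_{n\ge k}K(n-j)^\theta\le1\quad\Longrightarrow\quad\tf(\gb,h)=0.
\end{equation}
It holds in our generality: decomposing $Z_N$ according to the jump which enters $(N-k,N]$ gives $\bbE[Z_N^\theta]\le\rho_k\max_{n<N}\bbE[Z_n^\theta]$ for $N\ge k$.

\begin{lemma}\label{coarse}
Assume \eqref{K}. Let $0<\theta\le s\le1$, with $s<2\ts$. There is $c_0=c_0(K,s)>0$ such that, for even $L\ge n_\star$ and $\lambda\ge0$,
\[
\bbE\big[(Y_L^{(s)})^\theta\big]\sum_{j\ge1}j^{-(1+\ga)\theta}e^{-\lambda j}\le c_0\quad\Longrightarrow\quad\theta\,\tf(\gb,h)\le\lambda.
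\]
\end{lemma}

\begin{proof}
For a block $(a,b]$, put
\[
X_{a,b}:=\sum_{a<d\le f\le b}\big((d-a)(b+1-f)\big)^{-(1+\ga)/2}Z_{[d,f]}.
\]
Bound $X_{a,b}^s$ by the sum of the $s$-th powers of its terms, and average over the integers $a\in[0,L/2)$ and $b\in(L/2,L]$. Since $s(1+\ga)/2<1$, each coefficient has average at most $CL^{-s(1+\ga)}$. The average of $X_{a,b}^s$ is thus at most $C(Y_L^{(s)})^s$. By Jensen's inequality and stationarity, there is $m\ge1$ with $\bbE[X_{0,m}^\theta]\le C\bbE[(Y_L^{(s)})^\theta]$.

Cut the line into blocks of length $m$. Consider a jump from the $f$-th site of a block to the $d$-th site of the $j$-th next block, and let $f'=m+1-f$. Its length is $(j-1)m+f'+d-1\ge j\sqrt{f'd}$, so its weight is at most $Cj^{-(1+\ga)}(f'd)^{-(1+\ga)/2}$. Summing over the visited blocks gives
\[
Z_{km}\le\sum_{r\ge1}\ \sum_{0=i_0<\dots<i_r=k}\ \prod_{l=1}^rC(i_l-i_{l-1})^{-(1+\ga)}X_{(i_l-1)m,i_lm}.
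\]
We take the $\theta$-th power term by term and use independence. If $c_0$ is small, this gives $e^{-\lambda k}\bbE[Z_{km}^\theta]\le\sum_{r\ge1}2^{-r}$, and Jensen's inequality concludes.
\end{proof}

\subsection{A moment bound for multilinear sums}

Given IID variables $x_1,\dots,x_L$ and a kernel $g$, let
\[
I_k(g):=\sum_{1\le n_1<\dots<n_k\le L}g(n_1,\dots,n_k)\,x_{n_1}\cdots x_{n_k}.
\]
For $q\in(1,2]$ we have
\begin{equation}\label{chaos}
\bbE|I_k(g)|^q\le A^k\sum|g|^q,\qquad A:=16\big(\bbE|x_1|^q+L^{q-1}|\bbE x_1|^q\big).
\end{equation}
Indeed, martingale differences satisfy $\bbE|\sum D_n|^q\le2\sum\bbE|D_n|^q$ \cite{vBE}. Treating the mean of $x_n$ by H\"older's inequality, we get $\bbE|\sum H_nx_n|^q\le A\sum\bbE|H_n|^q$ for predictable $H$. Then \eqref{chaos} follows by induction on $k$.

\section{The moment exponent: the proof of Theorem \ref{T1}}\label{S4}

\subsection{Definition and first properties}

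In this section $h\in[0,h_c]$. We set
\[
\kappa=\kappa(h):=\sup\{\theta>0:\bbE[Z_n^\theta]\le1\text{ for all }n\}.
\]
By \eqref{super}, $\bbE[Z_{kn}^\theta]\ge\bbE[Z_n^\theta]^k$. Hence $\theta\le\kappa$ as soon as $\bbE[Z_n^\theta]$ grows at most polynomially. We claim that
\begin{equation}\label{kappa}
\ts\le\kappa(h)<\infty,\qquad\kappa(0)\ge1,\qquad\kappa(h)<1\ \text{ if }h>0.
\end{equation}
The bound $\kappa\ge\ts$ follows from Lemma \ref{rare}, since $Y_{n+1}\ge K(n+1)\zeta_1Z_{1,n+1}$. For some $\gep>0$, the event $\{\xi_1,\dots,\xi_n\ge e^\gep\}$ has positive probability. It forces $Z_n>1$ when $n$ is large, so $\kappa<\infty$. By Jensen's inequality and Fatou's lemma, $\bbE[Z_n^\theta]\le1$ for all $\theta\le\kappa$. The last two claims follow, because $\bbE[Z_n]$ equals $u(n)$ for $h=0$ and diverges for $h>0$.

\begin{lemma}\label{tail}
We have $\bbP[M_0>x]\le x^{-\kappa}$ for all $x>0$. For each $\theta>\kappa$ there are $c>0$ and $\ell\in\mathbb N$ such that
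\begin{equation}\label{peak}
\bbP\big[\max_{n\le\ell j}Z_n>2^j\big]\ge c\,2^{-\theta j}\qquad\text{for all integers }j\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Let $x\ge1$. We restart at the first time $Z$ exceeds $x$, and iterate using \eqref{super}. This gives
\[
\bbP\big[\max_{n\le N}Z_n>x\big]^k\le\bbP\big[\max_{n\le kN}Z_n>x^k\big]\le kNx^{-k\kappa}.
\]
Take $k$-th roots, then let $k\to\infty$ and $N\to\infty$.

For \eqref{peak}, there are $\ell$ and $x\ge2$ with $\bbP[Z_\ell>x]>x^{-\theta}$. Otherwise all moments of order less than $\theta$ would be bounded, contradicting $\theta>\kappa$. With $k=\lceil j/\log_2x\rceil\le j$, \eqref{super} gives $\bbP[Z_{k\ell}>2^j]\ge x^{-k\theta}\ge x^{-\theta}2^{-\theta j}$.
\end{proof}

\subsection{Comparing sums with maxima}

The following lemma is the key step.

\begin{lemma}\label{key}
For $s>\kappa$ there is $C$ with the following property. Let $(V_n)_{n\ge1}$ be non-negative and $(\cF_n)$-adapted, with $V_m\ge V_nZ_{n,m}$ for $m\ge n$. Then for all $L\ge1$ and $y>0$,
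\[
\bbP\Big[\sum_{n=1}^LV_n^s>2y^s\Big]\le C\,\bbP\Big[\max_{n\le CL}V_n>y\Big].
\]
\end{lemma}

\begin{proof}
Fix $\theta\in(\kappa,s)$, and take $c,\ell$ from \eqref{peak}. Let $\sigma:=\inf\{n:V_n>y\}$, $J:=\lceil s^{-1}\log_2L\rceil$ and $L':=L+\ell J\le CL$. Conditioning on $\cF_n$ gives
\[
\bbP[n<\sigma\le n+\ell j]\ge c\,2^{-\theta j}\,\bbP[\sigma>n,\ V_n>2^{-j}y].
\]
For $1\le j\le J$, the sum of the left-hand side over $n\le L$ is at most $\ell j\,\bbP[\sigma\le L']$. Therefore $\Sigma:=\sum_{n\le L}V_n^s\ind_{\{\sigma>n,\,V_n>2^{-J}y\}}$ satisfies
\[
\bbE[\Sigma]\le\sum_{j=1}^J(2^{1-j}y)^s\,c^{-1}2^{\theta j}\ell j\,\bbP[\sigma\le L']\le Cy^s\,\bbP[\sigma\le L'].
\]
On $\{\sigma>L\}$ we have $\sum_{n\le L}V_n^s\le\Sigma+y^s$. Markov's inequality concludes.
\end{proof}

\begin{proposition}\label{sum}
For $s>\kappa$, the variable $S:=(\sum_{n\ge0}Z_n^s)^{1/s}$ satisfies $\bbP[S>x]\le Cx^{-\kappa}$ for all $x>0$. For $0<\theta<\kappa$,
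\begin{equation}\label{chi}
\chi_L(\theta,h):=\sum_{n=0}^{L-1}\bbE[Z_n^\theta]\le L^{1-\theta/\kappa+o(1)}\qquad\text{as }L\to\infty.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemmas \ref{key} and \ref{tail} with $V_n=Z_n$, and let $L\to\infty$. By H\"older's inequality, $\chi_L\le L^{1-\theta/s}\bbE[S^\theta]$. Here $s$ can be taken arbitrarily close to $\kappa$.
\end{proof}

\begin{proposition}\label{crit}
If $\ts<\kappa(h)\le1$, then $h<h_c$. In particular, if $h_c>0$, then $\kappa(h_c)=\ts$.
\end{proposition}

\begin{proof}
For $\theta\in(\ts,\kappa)$, the quantities in \eqref{dglt} satisfy
\[
\sum_{k=1}^L\rho_k\le C\chi_L(\theta,h)\sum_{m=1}^L\sum_{n\ge m}K(n)^\theta\le L^{1-\theta/\kappa+(2-(1+\ga)\theta)_++o(1)}.
\]
If $\theta$ is close to $\kappa$, this is $o(L)$, so $\rho_k<1$ for some $k$. Since $\rho_k$ is continuous in $h$, \eqref{dglt} applies at some $h'>h$. The last claim follows from \eqref{kappa}.
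\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{T1}]
If $\kappa(0)=1$, then $h_c>0$ by Proposition \ref{crit}. It remains to show that $\kappa(0)>1$ implies $\ga<1$, $\kappa(0)\ge1/(1-\ga)$ and $h_c=0$.

By \eqref{ren}, $\chi_L(1,0)=L^{\min(\ga,1)+o(1)}$. Comparing with \eqref{chi} gives $\min(\ga,1)\le1-1/\kappa(0)$, which proves the first two claims. Suppose now that $h_c>0$. For $\theta<1<\theta'$ we have $Z_n(0)\le Z_n(h_c)^\theta+Z_n(0)^{\theta'}$, and so
\[
\chi_L(1,0)\le\chi_L(\theta,h_c)+\chi_L(\theta',0).
\]
Take $\theta$ just below $\kappa(h_c)<1$ and $\theta'$ just below $\kappa(0)$. By \eqref{chi}, the right-hand side is $O(L^{\ga/2})$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The case $\ga\ge1$ is part of Theorem \ref{T1}. If $1-\gamma^{-1}\le\ga<1$, then $1/(1-\ga)\ge\gamma$, so $Z_{n_\star}(0)\ge K(n_\star)\xi_{n_\star}$ has an infinite moment of order $1/(1-\ga)$.

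If $\ga<1-\gamma^{-1}$, choose $q\in(1/(1-\ga),\gamma)$, so that $\sum u(n)^q<\infty$. At $h=0$ we have $W_L=1+\sum_{k\ge1}I_k(g_k)$, with $x_n=\gb\go_n$, $g_k=\prod_{i=1}^ku(n_i-n_{i-1})$ and $n_0=0$. By \eqref{chaos}, $W_L$ is bounded in $L^q$ for small $\gb$. Since $Z_L\le W_L$, we get $\kappa(0)\ge q$, and hence $h_c=0$.
\end{proof}

\section{Disorder irrelevance: the proof of Theorem \ref{T2}}\label{S5}

By the previous section, $\ga<1$ and $\kappa(0)>1$. We first control the martingale $W_n$ at $h=0$. We then show that $Y_L$ is large with high probability when $L$ is a large multiple of the pure correlation length.

\subsection{The square function}

At $h=0$, set $D_n:=W_n-W_{n-1}=Z_n-\bbE[Z_n\,|\,\cF_{n-1}]$. We claim that
\begin{equation}\label{square}
\Big(\sum_{n\ge1}D_n^2\Big)^{1/2}\in L^q\qquad\text{for some }q>1.
\end{equation}
If $\kappa(0)<2$, Proposition \ref{sum} gives $(\sum Z_n^2)^{1/2}\in L^q$ for $q\in(1,\kappa(0))$. Then \eqref{square} follows from Stein's inequality \cite{St}: for $1<q<\infty$,
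\[
\Big\|\Big(\sum\bbE[Z_n\,|\,\cF_{n-1}]^2\Big)^{1/2}\Big\|_q\le C_q\Big\|\Big(\sum Z_n^2\Big)^{1/2}\Big\|_q.
\]
If $\kappa(0)\ge2$, then $\xi_1\in L^2$ and $\bbE[D_n^2]\le1$. By orthogonality in the expansion of $W_n$, for $z\in(0,1]$,
\[
\sum_{n\ge1}z^n\bbE[D_n^2]=\sum_{k\ge1}\Big(\mathrm{Var}(\xi_1)\sum_{n\ge1}z^nu(n)^2\Big)^k.
\]
This is finite for $z<1$, so $\mathrm{Var}(\xi_1)\sum_{n\ge1}u(n)^2\le1$. The inequality is strict by assumption, and \eqref{square} holds with $q=2$.

\subsection{A first moment estimate}

Fix a small $\gep>0$ and a large $T$. Let $\ell:=1/\tf(0,h)$ and $L:=\lceil T\ell\rceil$, with $h\to0+$. Let $\bP_h$ be the renewal law with inter-arrival distribution $e^{h-n/\ell}K(n)$. Karamata's theorems give
\[
h\asymp\ell K(\ell),\qquad\bE_h[\tau_1]\asymp h\ell,\qquad\bE_h[\tau_1^2]\asymp h\ell^2.
\]
There are at least $c\gep T/h$ integers $k$ with $\bE_h[\tau_k]/L\in[1-3\gep,1-2\gep]$. They all satisfy $k+1\le R/h$, where $R:=CT$. For these $k$, Chebyshev's inequality shows that $\tau_k/L\in[1-4\gep,1-\gep]$ with $\bP_h$-probability at least $1-C/(\gep^2T)$.

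Let $Y'$ be the part of $Y_L$ due to trajectories with at most $R/h$ points. By \eqref{mean}, for $T$ large and then $h$ small,
\begin{align*}
\bbE[Y']&\ge K(L)\sum_{k+1\le R/h}\bE_h\big[e^{\tau_k/\ell}(L-\tau_k)_+\big]\\
&\ge c\gep^2T^{1-\ga}e^{(1-4\gep)T}\ge2e^{(1-4\gep)T}.
\end{align*}

\subsection{Concentration}

Let $\mathcal N$ and $f$ be the cardinality and the maximum of $\tau\cap[0,L]$. We can write
\[
Y'=\frac{K(L)}{\bar K(L)}\sum_{d=1}^L\xi_dX_d,\qquad X_d:=\bE\Big[g_d(\tau)\prod_{n\in\tau\cap[1,L]}\xi_{d+n}\Big],
\]
where $K(L)/\bar K(L)\sim\ga/L$ and
\[
g_d(\tau):=e^{h\mathcal N}\ind_{\{\mathcal N\le R/h,\ f\le L-d\}}\frac{\bar K(L)}{\bar K(L-f)}\in[0,e^R].
\]
The $n$-th increment of the martingale $X_d^n:=\bbE[X_d\,|\,\cF_{d+n}]$ is bounded in absolute value by $e^R|D_n|$, shifted by $d$. Burkholder's inequality \cite{Bu} bounds the $L^q$ norm of a sum of martingale differences by $C_q$ times that of its square function. Hence, by \eqref{square}, $\|X_d-X_d^m\|_q\to0$ as $m\to\infty$, uniformly in $d$ and $h$.

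For fixed $m$, the variables $\xi_dX_d^m$ are $m$-dependent and uniformly integrable, so their centered average over $d$ tends to zero in $L^1$. Since $\xi_d$ is independent of $X_d-X_d^m$, it follows that $\bbE|Y'-\bbE Y'|\to0$. Therefore $\bbP[Y_L\ge e^{(1-4\gep)T}]\to1$, and Lemma \ref{rare} gives
\[
\liminf_{h\to0+}\frac{\tf(\gb,h)}{\tf(0,h)}\ge1-4\gep-\frac CT.
\]
Let $T\to\infty$ and $\gep\to0$. The annealed bound completes the proof. \qed

\section{Infinite order transition: the proof of Theorem \ref{T3}}\label{S6}

Here $h_c>0$, and so $\kappa(h_c)=\ts$ by Proposition \ref{crit}.

\subsection{A differential inequality}

Let $0<\theta\le s\le1$, and let $(P_i)$ be a finite family of non-zero partition functions. Let $P_i(m)\le P_i$ be the sum of the terms of $P_i$ which contain $\zeta_m$, so that $\partial_hP_i=\sum_mP_i(m)$. With $U:=(\sum_iP_i^s)^{1/s}$ and $U(m):=(\sum_iP_i(m)^s)^{1/s}\le U$, we have
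\begin{equation}\label{diff}
\partial_hU^\theta=\theta U^{\theta-s}\sum_{i,m}P_i^{s-1}P_i(m)\le U^{\theta-s}\sum_mU(m)^s\le\sum_mU(m)^\theta.
\end{equation}
In particular $\partial_h\bbE[Z_n^\theta]\le\sum_{m=1}^n\bbE[Z_m^\theta]\bbE[Z_{n-m}^\theta]$. Thus $G(h):=\sum_{n<N}e^{-\lambda n}\bbE[Z_n^\theta]$ satisfies $G'\le G^2$. It follows that $G(h_c+v)\le2G(h_c)$ if $v\le1/(2G(h_c))$.

Let $\theta<\ts$, and write $\chi_L:=\chi_L(\theta,h_c)\ge1$. We apply this bound with $\lambda=0$ and $N=L$, and then with $\lambda=L^{-1/2}$ and $N\to\infty$. In the second case $G(h_c)\le\chi_L+1$, because $\bbE[Z_n(h_c)^\theta]\le1$. We obtain
\begin{equation}\label{step}
v\le\frac1{4\chi_L}\quad\Longrightarrow\quad\chi_L(\theta,h_c+v)\le2\chi_L\ \text{ and }\ \theta\,\tf(\gb,h_c+v)\le L^{-1/2}.
\end{equation}
Given $\gep>0$, \eqref{chi} yields $\chi_L\le CL^\gep$ for $\theta$ close to $\ts$. Hence $\tf(\gb,h_c+v)=O(v^{1/(2\gep)})$, which is the first claim of the theorem.

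\subsection{The tail of a block at criticality}

We now assume \eqref{K}, and fix $s\in(\ts,\min(1,2\ts))$. To prove \eqref{ess}, we show that if $\chi_L$ is too large for \eqref{step} to suffice, then $Y_L^{(s)}$ is small enough for Lemma \ref{coarse}. At $h=h_c$, set
\[
B_L:=\sup_{z>0}z^{\ts}\sum_{n=0}^{L-1}\bbP[Z_n>z]\in[1,L].
\]

\begin{lemma}\label{block}
At $h=h_c$, for all $L\ge n_\star$ and $x>0$,
\[
\bbP[Y_L^{(s)}>x]\le C\,\frac{1+\log B_L}{B_L}\,x^{-\ts}.
\]
\end{lemma}

\begin{proof}
Fix $y>0$. Let $E_{n,j}$ be the event that $M_n>y$ and $M_{n+i}\le y$ for all $0<i<j$. It is independent of $Z_n$, and its probability $r_j$ does not depend on $n$. As $n$ ranges over $j$ consecutive non-negative integers, the events $\{Z_n>z\}\cap E_{n,j}$ are disjoint, and they are contained in $\{M_0>yz\}$. For $j\le L$, we cover $[0,L)$ by at most $2L/j$ such intervals. Lemma \ref{tail} then gives $r_j\le y^{-\ts}\min(1,2L/(jB_L))$. Decomposing according to the last $d$ with $M_d>y$, we get
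\begin{equation}\label{max}
\bbP\Big[\max_{1\le d\le L}M_d>y\Big]=\sum_{j=1}^Lr_j\le CL\,\frac{1+\log B_L}{B_L}\,y^{-\ts}.
\end{equation}

We now use Lemma \ref{key} twice. We first take $V_n=(\sum_{d=1}^{n\wedge L}Z_{[d,n]}^s)^{1/s}$, for which $\sup_nV_n^s\le\sum_{d=1}^L(\zeta_dM_d)^s$. We then take $V_n=\zeta_{L+1-n}M_{L+1-n}$, in the reflected environment $(\xi_{L+1-n})_n$. This is allowed, since the reflected partition function from $d$ to $d'<d$ is $\zeta_{d'}Z_{d',d}/\zeta_d$. We obtain
\begin{align*}
\bbP\Big[\sum_{1\le d\le f\le L}Z_{[d,f]}^s>4y^s\Big]&\le C\,\bbP\Big[\sum_{d=1}^L(\zeta_dM_d)^s>2y^s\Big]\\
&\le C\,\bbP\Big[\max_{|d|\le CL}\zeta_dM_d>y\Big].
\end{align*}
Finally, $K(n_\star)\zeta_dM_d\le M_{d-n_\star}$ and $LK(L)^{\ts}\le C$. The lemma follows from \eqref{max} and a union bound.
\end{proof}

\subsection{Proof of \eqref{ess}}

Let $D$ be large, let $t\ge D$, and set
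\[
\theta:=\ts-1/t,\qquad\Lambda:=Dt^3\log t,\qquad v:=1/(8\Lambda).
\]
Constants below depend neither on $D$ nor on $t$. It suffices to prove that $\theta\,\tf(\gb,h_c+v)\le e^{-t/2}$. If $\chi_{2\lceil e^t\rceil}\le\Lambda$, this follows from \eqref{step}. Otherwise, let $L\le2\lceil e^t\rceil$ be the smallest even integer with $\chi_L>\Lambda$. Each term of $\chi_L$ is at most one, so $L\ge\Lambda\ge n_\star$ and $\chi_L\le2\Lambda$.

If $X\ge0$ and $\bbP[X>x]\le ax^{-\ts}$ for all $x>0$, then $\bbE[X^\theta]\le ta^{\theta/\ts}$. We use this three times, at $h=h_c$. For $X=Z_n$ with $n$ uniform in $[0,L)$, it gives
\[
\Lambda\le\chi_L\le tL(B_L/L)^{\theta/\ts}\le CtB_L.
\]
Thus $B_L\ge cDt^2\log t$. Next, with $S_L:=(\sum_{n<L}Z_n^s)^{1/s}$, Lemma \ref{block} and Proposition \ref{sum} give
\begin{equation}\label{two}
\bbE\big[(Y_L^{(s)})^\theta\big]\le\frac C{Dt},\qquad\bbE[S_L^\theta]\le Ct.
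\end{equation}

These two bounds extend to $h\in[h_c,h_c+v]$, with larger constants. Indeed, \eqref{diff} and \eqref{step} give $\partial_h\bbE[S_L^\theta]\le\chi_L(\theta,h)\bbE[S_L^\theta]\le4\Lambda\bbE[S_L^\theta]$, which settles the second bound. For the family $(Z_{[d,f]})_{1\le d\le f\le L}$, the variable $U(m)$ is a product of three independent factors. One is $\zeta_m$, and the other two are stochastically smaller than $S_L$. Hence
\[
\partial_h\bbE\big[(Y_L^{(s)})^\theta\big]\le CLK(L)^\theta t^2\le Ct^2.
\]
Since $vt^2\le1/(Dt)$, this settles the first bound.

For $\lambda=e^{-t}$ we have $\sum_jj^{-(1+\ga)\theta}e^{-\lambda j}\le Ct$. If $D$ is large, \eqref{two} and Lemma \ref{coarse} therefore give $\theta\,\tf(\gb,h_c+v)\le e^{-t}$. \qed

\section{The critical point shift: the proof of Theorem \ref{T4}}\label{S7}

We assume \eqref{K} and \eqref{G}, and take $\gb$ small. Constants do not depend on $\gb$. In Sections \ref{up}--\ref{marg} we take $\ga\in[1-\gamma^{-1},1)$. There we prove (i), and we show that $h_c(\gb)\asymp\gb^\nu$ in case (ii).

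\subsection{Upper bounds}\label{up}

\begin{lemma}\label{upper}
For each $\delta>0$ there is $C$ such that $\bbP[Y_L(0)\ge\delta]\ge\delta$ implies $h_c\le CL^{-\ga}$.
\end{lemma}

\begin{proof}
Let $\theta=\ts/2$. Separate the trajectories with at most $\gep L^\ga$ points from the others. By \eqref{mean} and Lemma \ref{rare} at $h_c$,
\[
\delta^{1+\theta}\le\bbE[Y_L(0)^\theta]\le(C\gep)^\theta+Ce^{-\theta\gep L^\ga h_c}.
\]
It remains to choose $\gep$ small.
\end{proof}

Let $\bar u>0$, $x_n:=\bar u(\zeta_n-1)$ and $H(n):=\sum_{i=1}^nu(i)$. Expanding the weights gives
\begin{equation}\label{exp}
\hat Y_L:=K(L)\sum_{1\le d<f\le L}Z_{d,f}/\zeta_f=g_0+\sum_{k\ge1}I_k(g_k).
\end{equation}
Here $g_0=K(L)\sum_{d<f}u(f-d)$, which has a positive limit as $L\to\infty$, and
\[
g_k(n_1,\dots,n_k)=\frac{K(L)H(n_1-1)H(L-n_k)}{\bar u}\prod_{i=2}^k\frac{u(n_i-n_{i-1})}{\bar u}.
\]

Take $h=0$ and $\bar u=u(L)$. The first fraction is then bounded, and $Y_L\ge(1-\gb)^2\hat Y_L$. Replace $x_n$ by $x_n\wedge1$, which can only decrease $\hat Y_L$. For $q\in(\gamma,2]$, put
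\[
\varrho:=L(\gb\bar u)^\gamma,\qquad\Sigma:=\frac1L\sum_{n=1}^L(u(n)/\bar u)^q\ge c.
\]
By \eqref{G}, $|\bbE[x_1\wedge1]|\le C\varrho/L$ and $\bbE|x_1\wedge1|^q\le C\varrho/(L(q-\gamma))$. If $\varrho\le1$, then \eqref{chaos} gives, for the truncated variables and uniformly in $q$,
\[
\bbE|I_k(g_k)|^q\le\Big(\frac{C\varrho\Sigma}{q-\gamma}\Big)^k.
\]
If $\varrho\Sigma/(q-\gamma)$ is below a small constant, then $\bbP[\hat Y_L\ge g_0/2]\ge1/2$, and Lemma \ref{upper} applies.

In case (ii), fix $q$ with $q(1-\ga)<1$. Then $\Sigma\le C$, and we may take $L=\lfloor c\gb^{-\nu/\ga}\rfloor$. Thus $h_c\le C\gb^\nu$. In case (i), take $q=\gamma+1/\log L$. Then $\varrho\le C\gb^\gamma$ and $\Sigma\le C\log L$, so we may take $L=\lfloor\exp(c\gb^{-\gamma/2})\rfloor$. This is the upper bound in (i).

\subsection{Lower bounds from rare patterns}

Consider a translation invariant rule which declares a finite set $I\subset\mathbb Z$ to be a \emph{pattern} or not, according to $(\xi_i)_{i\in I}$. Under $\tilde\bbP$, let $\tau$ have law $\bP$, and let $(\xi_{\tau_i})_{i\ge1}$ be IID, independent of $\tau$, with the size-biased law $x\,\bbP[\xi_1\in\mathrm dx]$.

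\begin{lemma}\label{pattern}
There are $D,c>0$, depending only on $K$, with the following property. Suppose that for some $p>0$ and $m\ge1$,
\begin{gather*}
\bbP[\text{some pattern has minimum }0]\le p,\\
\tilde\bbP[\{\tau_1,\dots,\tau_m\}\text{ contains a pattern}]\ge Dmp^\ga.
\end{gather*}
Then $h_c\ge cp^\ga$.
\end{lemma}

\begin{proof}
Fix $\theta\in(\ts,1)$, then a small $\gep$, then a large $D$. Since $p^\ga\le1/D$, there is an even $L\ge n_\star$ with $\gep/2\le Lp\le\gep$. The event $E$ that $[1,L]$ contains a pattern has probability at most $\gep$. Size-biasing along each trajectory gives
\[
\bbE[Y_L(0)\ind_{E^c}]\le LK(L)\sum_{k\ge0}(1-Dmp^\ga)^{\lfloor k/m\rfloor}=\frac{LK(L)}{Dp^\ga}\le\gep.
\]
Let $h=\gep L^{-\ga}$. By \eqref{mean}, $\bbE[Y_L(0)]\le C$ and $\bbE[Y_L(h)-Y_L(0)]\le C\gep$. Jensen's and H\"older's inequalities now give $\bbE[Y_L(h)^\theta]\le C\gep^\theta+C\gep^{1-\theta}$. Lemma \ref{coarse}, with $s=1$ and $\lambda=0$, shows that $\tf(\gb,h)=0$.
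\end{proof}

In case (ii), we take as patterns the singletons $\{n\}$ with $\go_n>x$, and $m=1$. The first probability is at most $Cx^{-\gamma}$, and the second is at least $c\gb x^{1-\gamma}$. The lemma applies when $x$ is a large multiple of $\gb^{-1/(1-\gamma(1-\ga))}$, and gives $h_c\ge c\gb^\nu$.

\subsection{The marginal case}\label{marg}

Let $\ga=1-\gamma^{-1}$, and let $R$ be a large constant. Let $\Delta$ be the power of two with $R\le\gb^\gamma\Delta^2<4R$. Let $j_*$ be the least integer with $2^{j_*}\ge3\log\Delta$. For $0\le j\le j_*$, set
\[
\Delta_j:=2^{-j}\Delta,\qquad w_j:=10\Delta-4\Delta_j,\qquad J_j:=[w_j,w_j+\Delta_j]\cap\mathbb Z.
\]
Note that $w_{j+1}=w_j+2\Delta_j$ and $\Delta_j\ge\Delta/(6\log\Delta)$. Given $w\in J_{j+1}$, we call $(w',w'')\in J_j^2$ \emph{admissible} if
\[
y:=w'+w''-w\in[w_j-2\Delta_j,\,w_j-\Delta_j].
\]
This holds whenever $w'$ and $w''$ lie in $w_j+[\Delta_j/4,\Delta_j/2]$. The number of admissible pairs is thus between $\Delta_j^2/16$ and $4\Delta_j^2$.

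For $w\in J_0$, a $(0,w)$-\emph{cluster} is a singleton $\{n\}$ with $\gb\go_n>e^{w/\gamma}$. For $w\in J_{j+1}$, a $(j+1,w)$-cluster is the union of a $(j,w')$-cluster $I'$ and a $(j,w'')$-cluster $I''$, where $(w',w'')$ is admissible and
\[
\max I'<\min I''\le\min I'+e^y.
\]

\emph{Clusters are rare under $\bbP$.} The expected number of $(j,w)$-clusters with minimum $0$ is at most $a_je^{-w}$, where $a_0:=C\gb^\gamma$ and $a_{j+1}:=4\Delta_j^2a_j^2$. This follows by induction, because $I'$ and $I''$ are disjoint and there are at most $e^y$ choices for $\min I''$. Solving the recursion gives $a_j=\Delta_j^{-2}(a_0\Delta^2)^{2^j}$.

\medskip

\emph{Clusters are less rare under $\tilde\bbP$.} Let $s_j:=w_j-3\Delta_j$. Let $m_j$ be the least power of two which is at least $e^{\ga(w_j-6\Delta_j)}$. Thus $m_0=1$ and $1\le m_{j+1}e^{-\ga(w_j-\Delta_j)}\le2$. Let $E_j(w)$ be the event that $\{\tau_1,\dots,\tau_{m_j}\}$ contains a $(j,w)$-cluster and $\tau_{m_j}\le e^{s_j}$. We claim that for small $\gb$,
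\begin{equation}\label{ind}
\tilde\bbP[E_j(w)]\ge b_jm_je^{-\ga w}\qquad\text{for all }w\in J_j,
\end{equation}
where $b_0:=c\gb^\gamma$ and $b_{j+1}:=c_1\Delta_j^2b_j^2$, with $c,c_1>0$ independent of $R$. Explicitly, $b_j=4c_1^{-1}\Delta_j^{-2}(c_1b_0\Delta^2/4)^{2^j}$, which is at most $\Delta^{C(R)}$.

For $j=0$, \eqref{ind} follows from \eqref{G}. Assume it at rank $j<j_*$. Split the first $m_{j+1}$ steps of $\tau$ into $n:=m_{j+1}/m_j$ IID groups of $m_j$ steps. Using extra randomness, independently for each group, we give each group at most one label in $J_j$. The label $w'$ is given only when the group's copy of $E_j(w')$ holds, and with probability exactly $(1-e^{-\ga})b_jm_je^{-\ga w'}$. This can be arranged by treating the labels in decreasing order, since those above $w'$ use a mass at most $e^{-\ga}b_jm_je^{-\ga w'}$.

Fix $w\in J_{j+1}$ and a small constant $c_2\le1/2$. Take an admissible pair $(w',w'')$, and indices $i\le n/2$ and $i<i'\le i+c_2e^{\ga y}/m_j$. Then $i'\le n$. Consider the event that the groups $i$ and $i'$ have labels $w'$ and $w''$, and that
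\begin{itemize}
\item no other group has a label;
\item the groups strictly between $i$ and $i'$ have total length at most $e^y/2$;
\item the groups other than $i$ and $i'$ have total length at most $e^{s_{j+1}}/2$.
\end{itemize}
We have $\bP[\tau_k>x]\le k\bE[\tau_1\wedge x]/x\le Ckx^{-\ga}$. Hence these three conditions fail with probabilities at most $2b_je^{-\ga\Delta_j}$, $Cc_2$ and $Ce^{-\ga\Delta_j}$ respectively. They therefore hold together with probability at least $1/2$, and they are independent of the groups $i$ and $i'$.

Labelled groups have length at most $e^{s_j}\le e^y/4$, so our event implies $E_{j+1}(w)$. Different choices of $(w',w'',i,i')$ give disjoint events. Since $e^{\ga y}/m_j\ge e^{4\ga\Delta_j}/2$ is large, we get
\begin{align*}
\tilde\bbP[E_{j+1}(w)]&\ge c\sum_{(w',w'')}\frac{m_{j+1}}{m_j}\,\frac{e^{\ga y}}{m_j}\,b_j^2m_j^2e^{-\ga(w'+w'')}\\
&\ge c_1\Delta_j^2b_j^2m_{j+1}e^{-\ga w}.
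\end{align*}
This proves \eqref{ind}.

\medskip

\emph{Conclusion.} We take as patterns the $(j_*,w_{j_*})$-clusters, with $p=a_{j_*}e^{-w_{j_*}}$ and $m=m_{j_*}$. If $R$ is large, then
\[
b_{j_*}/a_{j_*}^\ga\ge c\Delta^{-2}(cR^{1-\ga})^{2^{j_*}}\ge c\Delta,
\]
which exceeds $D$ for small $\gb$. Lemma \ref{pattern} gives $h_c\ge c(\Delta^{-2}e^{-10\Delta})^\ga$. This completes the proof of (i). \qed

\subsection{The scaling window}

From now on $\ga>1-\gamma^{-1}$. By \eqref{ren}, we can choose integers $N=N_\gb\to\infty$ with $\gb u(N)N^{1/\gamma}\to1$. Given $\hat h>0$ and an even integer $T$, we set
\[
\bar u:=u(N),\quad m:=N\bar u,\quad h:=\hat h/m,\quad L:=TN,\quad x_n:=\bar u(\zeta_n-1).
\]
Then $N\bbE[x_1]\to\hat h$ and $x_n-\bbE[x_n]=(1+o(1))N^{-1/\gamma}\go_n$. The following lemma is a variant of the convergence theorem of \cite{Go}.

\begin{lemma}\label{limit}
Let $r\in[0,1/\gamma)$. Let $(g_k)_{k\ge1}$ be kernels depending on $\gb$, with
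\[
|g_k(n_1,\dots,n_k)|\le C^k\prod_{i=1}^k\Big(\frac{n_i-n_{i-1}}N\Big)^{-r},\qquad n_0:=0.
\]
Suppose that each $\bar g_k(t):=g_k(\lceil Nt_1\rceil,\dots,\lceil Nt_k\rceil)$ converges for almost all $0<t_1<\dots<t_k<T$. Then $\sum_kI_k(g_k)$ converges in law. If all the limit kernels vanish, it tends to zero in probability.
\end{lemma}

\begin{proof}
We extend the kernels by zero when two indices coincide. Fix $q\in(\gamma,2]$ with $qr<1$. The function $\bar g_k$ is dominated by $C^k\prod(t_i-t_{i-1})^{-r}$. It thus converges in $L^q$, and Dirichlet's integral gives $\|\bar g_k\|_q^q\le C^k/\Gamma(1+k(1-qr))$.

For $A\ge1$, the variables $x_n$ and $x_n\wedge A$ agree on $[1,L]$ with probability at least $1-CA^{-\gamma}$. For the truncated variables, \eqref{chaos} gives $\|I_k(g)\|_q\le C_A^k\|\bar g\|_q$ for every kernel $g$. We may therefore discard the large values of $k$. We may also replace each remaining $\bar g_k$ by a fixed linear combination of indicators of products of disjoint intervals. The error is arbitrarily small in probability, uniformly for small $\gb$. What remains is a polynomial in finitely many sums of the $x_n$ over intervals, and it converges in law by the stable limit theorem. The same estimates prove the last claim.
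\end{proof}

\subsection{Existence of the limit when $\ga<1$}

Lemma \ref{limit} applies to \eqref{exp}, with $r=1-\ga$. Replacing $x_n$ by its mean in the series shows that $\bbE[\hat Y_L]$ stays bounded. Moreover
\[
\bbE|Y_L-\hat Y_L|\le e^hLK(L)+\bbE|\zeta_1\zeta_2-1|\,\bbE[\hat Y_L]\to0.
\]
Hence, for $\theta\in(0,1)$, the limit $\phi(\theta,T,\hat h):=\lim_{\gb\to0}\bbE[Y_L(h)^\theta]$ exists.

Let $0<\hat h<\hat h'<\limsup mh_c(\gb)$. Along a sequence of values of $\gb$, we have $h':=\hat h'/m\le h_c$. For $j\ge0$, let $Y_{L,j}$ be the part of $Y_L(h')$ due to trajectories whose number of points lies in $(jm,(j+1)m]$. Along this sequence, \eqref{mean} and Lemma \ref{rare} give, for $\theta_0<\ts$,
\[
\bbE[Y_{L,j}]\le CT^{-\ga}e^{\hat h'(j+1)},\qquad\bbE[Y_{L,j}^{\theta_0}]\le C,
\]
with $C$ independent of $T$ and $j$. Choose $\eta>0$ with $\eta\hat h'<\ts(\hat h'-\hat h)$. Then choose $\theta_0$ such that $\theta:=(1-\eta)\theta_0+\eta>\ts$. Since $Y_L(h)\le\sum_je^{-(\hat h'-\hat h)j}Y_{L,j}$, H\"older's inequality gives
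\[
\bbE[Y_L(h)^\theta]\le C\sum_{j\ge0}e^{-\theta(\hat h'-\hat h)j}\big(T^{-\ga}e^{\hat h'j}\big)^\eta\le CT^{-\ga\eta}.
\]
Thus $\phi(\theta,T,\hat h)\le CT^{-\ga\eta}$. If $T$ is large, Lemma \ref{coarse} with $s=1$ and $\lambda=0$ now applies for \emph{all} small $\gb$. It gives $\liminf mh_c(\gb)\ge\hat h$.

It follows that $mh_c(\gb)$ converges. Since $m\sim c\gb^{-\nu}$ and $h_c\asymp\gb^\nu$, this proves (ii). \qed

\subsection{The constant when $\ga\ge1$}

Now $u$ is slowly varying, $\bar u\sim1/\mu_\gb$, and $1/m\sim\mu_\gb^{1-\gamma}\gb^\gamma$. We have $N\bbP[x_1>y]\to C_\bbP y^{-\gamma}$, with domination by $Cy^{-\gamma}$, and $x_1\ge-CN^{-1/\gamma}$. Integrating $(1+y)^\theta-1-\theta y$ by parts gives, for $\theta\in(0,\gamma)$,
\begin{equation}\label{psi}
N\log\bbE[(1+x_1)^\theta]\to\psi(\theta):=\theta\hat h-\theta C_\bbP\int_0^\infty\frac{1-(1+y)^{\theta-1}}{y^\gamma}\,\mathrm dy.
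\end{equation}
For $\theta<1$, the integral equals $\Gamma(2-\gamma)\Gamma(\gamma-\theta)/((\gamma-1)\Gamma(1-\theta))$. To prove (iii), we must therefore show that for small $\gb$, we have $h\le h_c$ if $\psi(\ts)<0$, and $h>h_c$ if $\psi(\ts)>0$.

\medskip

\emph{One block.} For $1\le d\le L$ and $j\ge1$, set
\[
Q_{d,j}:=\sum_{f=d}^LZ_{[d,f]}\sum_{n=jL+1}^{(j+1)L}K(n-f),\qquad\Pi_d:=\prod_{n=d+1}^L(1+x_n),
\]
and $Q_d:=\sum_jQ_{d,j}$. We claim that for fixed $T$, as $\gb\to0$,
\begin{equation}\label{one}
\max_d\bbE|Q_{d,1}-\Pi_d|\to0,\qquad\sup_{j\ge2}\max_d\,j^{1+\ga}\bbE[Q_{d,j}]\to0.
\end{equation}

Take any $d=d_\gb$. The variable $Q_d/\zeta_d$ is a shifted copy of $W_{L-d}$. Hence, after a shift, $Q_d/\zeta_d-\Pi_d$ is a multilinear series with kernels
\[
\Big(\prod_{i=1}^k\frac{u(n_i-n_{i-1})}{\bar u}-1\Big)\ind_{\{n_k\le L-d\}}.
\]
By Potter's bounds and Lemma \ref{limit}, it tends to zero in probability. Its mean tends to zero by dominated convergence. Its negative part is at most $\Pi_d$, which is uniformly integrable by \eqref{psi} with $\theta>1$. So it tends to zero in $L^1$, and so does $Q_d-\Pi_d$.

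Next, $\bbE[W_n]-\bbE[W_{n-1}]=(1-e^{-h})\bbE[Z_n]$, and $\bbE[W_{L-1}]$ is bounded by the above. Thus $\sum_{n<L}\bbE[Z_n]\le C_Tm$. For $j\ge2$ this gives $\bbE[Q_{d,j}]\le C_TmL^{-\ga}j^{-(1+\ga)}$. As $mL^{-\ga}\le N^{1-\ga}\bar u\to0$, \eqref{one} follows.

\medskip

\emph{Chaining the blocks.} Decompose $W_{kL}$ according to the successive blocks $((i-1)L,iL]$ visited by $\tau\setminus\{0\}$, up to the first one with $i>k$. Fix this list of blocks, and condition on the environment to the left of one of them. The weight of entering that block at its $d$-th site is then proportional to a probability vector $\mathsf p(d)$. This vector is a mixture of the normalized restrictions of $K(a+\cdot)$ to $[1,L]$, for $a\ge0$. By \eqref{K}, $K(a+d)\le CK(a+d')$ when $L/4\le d'\le L/2<d$. Hence
\begin{equation}\label{entrance}
\mathsf p([1,L/2])\ge c,\qquad\mathsf p(d)\le C/L\ \text{ for }d>L/2,
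\end{equation}
with constants depending only on $K$. Crossing the block and landing $j$ blocks further multiplies the total weight by a copy of $\sum_d\mathsf p(d)Q_{d,j}$, where the $Q_{d,j}$ are independent of the past.

Suppose that $\psi(\ts)<0$, and pick $\theta\in(\ts,1)$ with $\psi(\theta)<0$. Let $q_j$ be the supremum of $\bbE[(\sum_d\mathsf p(d)Q_{d,j})^\theta]$ over the vectors satisfying \eqref{entrance}. Then
\[
\bbE[W_{kL}^\theta]\le\sum_{i\ge1}\bP[(i-1)L<\tau_1\le iL]^\theta\ \sum_{r\ge0}\Big(\sum_{j\ge1}q_j\Big)^r,
\]
and the sum over $i$ is finite. By \eqref{one} and Jensen's inequality, $\sum_{j\ge2}q_j\to0$. To bound $q_1$, we replace $Q_{d,1}$ by $\Pi_d$ and split $[1,L]$ into the windows $((i-1)N,iN]$. In each window we factor out $\Pi_{iN}$, and apply Jensen's inequality to the remaining independent factor. By \eqref{psi} and \eqref{entrance},
\begin{align*}
q_1&\le C\sup_{\mathsf p}\sum_{i=1}^T\mathsf p\big(((i-1)N,iN]\big)^\theta e^{(T-i)\psi(\theta)}+o(1)\\
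&\le C\big(Te^{T\psi(\theta)/2}+T^{-\theta}\big)+o(1),
\end{align*}
with $C$ independent of $T$. For $T$ large and then $\gb$ small, $\sum_jq_j<1$. Hence $\bbE[W_{kL}^\theta]$ is bounded in $k$, and $h\le h_c$.

Suppose that $\psi(\ts)>0$. By concavity and \eqref{psi}--\eqref{entrance}, for $T$ large and then $\gb$ small,
\[
\bbE\Big[\Big(\sum_d\mathsf p(d)Q_{d,1}\Big)^{\ts}\Big]\ge\sum_d\mathsf p(d)\,\bbE[Q_{d,1}^{\ts}]\ge ce^{T\psi(\ts)/2}-o(1)\ge2.
\]
Keeping only the trajectories which visit every block, we get $\bbE[W_{kL}^{\ts}]\ge c2^k$. If $h\le h_c$, then $W_n\le\sum_{f=0}^nZ_f$ and \eqref{kappa} would give $\bbE[W_n^{\ts}]\le n+1$. Hence $h>h_c$, which proves (iii). \qed

\end{document}
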